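\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\mathsf e}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sph}{\mathrm{sph}}
\newcommand{\CLE}{\mathrm{CLE}}

\title{Loop lengths of the conformal loop ensemble on Liouville quantum gravity and Painlev\'e III}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The lengths of the nested loops in the critical $O(n)$ model on a random planar map converge to a multiplicative cascade. The same cascade records the quantum lengths of a conformal loop ensemble (CLE) on a Liouville quantum gravity (LQG) disk. We compute the joint Laplace functional of the area and of the lengths in all generations, in both the dilute and the dense phase. It is a Wronskian of two solutions of a Schr\"odinger equation, evaluated at the root of a string equation. For the number of loops longer than a given length, the potential comes from a Painlev\'e III transcendent. This determines the law of the longest loop on the disk, with both tails, and on the unit-area sphere, including the longest percolation loop on the Brownian sphere.
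\end{abstract}

\tableofcontents

\section{Introduction}

Loop models on random planar maps are a standard discretization of two-dimensional gravity coupled to matter. The partition functions of the $O(n)$ model were computed by Kostov~\cite{Kos89} and Kostov and Staudacher~\cite{KS}. Borot, Bouttier and Guitter~\cite{BBG} recovered them by cutting the map along its loops. Chen, Curien and Maillard~\cite{CCM} then proved that the lengths of the nested loops converge to a multiplicative cascade, whose offspring are the jumps of a stable L\'evy process. This cascade also gives the quantum lengths of the loops of a nested $\CLE_\kappa$ on an independent LQG disk~\cite{MSW1,MSW2,ACSW,AG}.

Several features of the cascade are known exactly. These include the first moments of additive functionals~\cite{CCM}, the law of the area~\cite{CCM,ADH}, and nesting statistics around marked points~\cite{BBD,HL}. Sun, Wu and Xu~\cite{SWX} computed the area transform of the surface obtained by removing any finite number of outermost loops. These results do not give the distribution of the set of lengths of all loops.

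The simplest open case is the length $L$ of the longest loop. By~\cite{CCM}, it is the scaling limit of the longest loop in the discrete model. Martingale inequalities give a polynomial bound on its upper tail, as for the largest label in other self-similar branching processes~\cite{Dad,BCR}. We know of no formula for its law, proved or conjectured. The difficulty is that the longest loop can belong to any generation, so the distribution function of $L$ solves a nonlinear equation involving an infinite product.

In this paper, we solve that equation for an arbitrary length-dependent weight on the loops. The first-passage transform of the L\'evy process turns it into a linear integral equation containing one unknown number. We solve the linear equation by inverse scattering, and read off the unknown number from the behavior of short loops.

\subsection{The Laplace functional of the loop lengths}

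Throughout, $\kappa\in(8/3,8)$ and
\[
\nu=\frac4\kappa,\quad a=\nu-1,\quad \alpha=|a|,\quad \beta=\nu+\frac12,\quad
\lambda=\frac{\cos\pi a}{\pi},\quad \theta=\min(2,2\nu),\quad \theta'=\max(2,2\nu).
\]
The loop weight of the $O(n)$ model is $n=2\pi\lambda$. The dilute phase is $\nu>1$ and the dense phase is $\nu<1$. With $K_\nu$ the modified Bessel function, put
\[
g_\nu(x)=\frac2{\Gamma(\nu)}\Big(\frac x2\Big)^\nu K_\nu(x),\qquad c_\nu=\frac{2^{1/2-\nu}\sqrt\pi}{\Gamma(\nu)},\qquad g=g_\nu,\quad c=c_\nu .
\]
Let $\P_\ell$ be the law of the cascade with boundary length $\ell$; see Section~\ref{sec:cascade}. We write $(\ell_u)$ for the lengths of its loops in all generations, the boundary excluded. The area $A$ is normalized by
\begin{equation}\label{eq:area}
\E_\ell[e^{-\mu A}]=g(\mu^{1/\theta}\ell).
\end{equation}

A \emph{weight} is a measurable function $\omega:(0,\infty)\to[0,1]$ that equals $1$ on some interval $(0,\varepsilon]$ and is not almost everywhere equal to $1$. The quantities
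\[
F(\ell,\mu)=\E_\ell\Big[e^{-\mu A}\prod_u\omega(\ell_u)\Big]
\]
for all weights determine the joint law of $A$ and the point process of lengths. To compute them, let $\chi(\cdot,\rho)\in L^2(\omega(h)dh)$ solve the linear equation
\begin{equation}\label{eq:marchenko}
\chi(\ell,\rho)+\lambda\int_0^\infty\frac{e^{-\rho(\ell+h)}}{\ell+h}\,\chi(h,\rho)\,\omega(h)\,dh=e^{-\rho\ell},\qquad \ell>0 .
\end{equation}
There is a unique solution for $\rho\in\Omega$, where $\Omega=\R$ if $\omega$ has bounded support and $\Omega=(0,\infty)$ otherwise. A prime on a function of $\rho$ denotes $\partial_\rho$. Set
\[
m(\rho)=\lambda\int_0^\infty e^{-\rho h}\chi(h,\rho)\,\omega(h)\,dh,\qquad V=2m' .
\]
Let $w_\pm$ be the solutions of $f''=Vf$ for which $w_\pm(\rho)-\rho^{1/2\pm a}$ decays exponentially as $\rho\to\infty$. We write $w=w_+$. We also write $r$ and $v$ for the solutions among $w_\pm$ with exponents $\frac12-\alpha$ and $\frac12+\alpha$, respectively. Finally, define
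\begin{equation}\label{eq:M}
\cM(\rho)=\rho^\theta+\theta\int_\rho^\infty\big(s^{\theta-1}-w(s)r(s)\big)\,ds,\qquad\rho>0 .
\end{equation}

\begin{theorem}\label{thm:main}
Let $\omega$ be a weight and $\mu\ge0$. The string equation $\cM(\rho)=\mu$ has a largest positive root $\rho$. For this root and every $\ell>0$,
\begin{equation}\label{eq:main}
F(\ell,\mu)=c\,\ell^{\beta}\int_\rho^\infty w(s)\chi(\ell,s)\,ds
=c\,\ell^{\beta-2}\big(w'(\rho)\chi(\ell,\rho)-w(\rho)\chi'(\ell,\rho)\big).
\end{equation}
Moreover, $\chi(\ell,\cdot)$ is the solution of $\chi''=(\ell^2+V)\chi$ that is asymptotic to $e^{-\rho\ell}$ as $\rho\to\infty$.
\end{theorem}

Thus one potential $V$ gives the answer for every boundary length and every value of $\mu$.

\subsection{The Painlev\'e equation}

Let $N$ be the number of loops longer than $1$; other thresholds follow by scaling. For $z\in(0,1]$, take the weight $\omega_z=1-z\mathbf 1_{(1,\infty)}$. Then $F(\ell,\mu)=\E_\ell[e^{-\mu A}(1-z)^N]$. Put
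\[
\sigma(\rho)=\frac{1-4a^2}8-\rho\,m(\rho),\qquad p(\rho)=\chi(1,\rho),\qquad I_f=f'p-fp' .
\]

\begin{theorem}\label{thm:piii}
For the weight $\omega_z$, the function $\sigma$ satisfies
\begin{equation}\label{eq:piii}
(\rho\sigma''-\sigma')^2=4a^2\sigma'^2+4\sigma'(\rho-\sigma')(\rho\sigma'-2\sigma),\qquad
\sigma(\rho)\sim\frac{z\lambda}2e^{-2\rho}\quad(\rho\to\infty).
\end{equation}
For $\rho>0$ we have $V=(a^2-\frac14)\rho^{-2}-2(\sigma/\rho)'$, $p=\sqrt{-\sigma'/(z\lambda)}$, and
\begin{equation}\label{eq:wexplicit}
w_\pm(\rho)=\rho^{\pm a}\sqrt{\rho-\sigma'(\rho)}\,
\exp\Big(\mp a\int_\rho^\infty\Big(\frac1{s-\sigma'(s)}-\frac1s\Big)ds\Big).
\end{equation}
The function $\cM$ is strictly increasing on $(0,\infty)$, and
\begin{equation}\label{eq:Mexplicit}
\cM=\rho\,wr-z\lambda I_wI_r .
\end{equation}
If $\kappa\le4$, this simplifies to $\cM=\rho^2-2\sigma$.
\end{theorem}

Equation~\eqref{eq:piii} is a sigma form of Painlev\'e III. Indeed, $S(s)=-\frac12\sigma(\sqrt{-s})$ solves
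\[
\Big(s\frac{d^2S}{ds^2}\Big)^2+\frac{dS}{ds}\Big(S-s\frac{dS}{ds}\Big)\Big(4\frac{dS}{ds}-1\Big)=a^2\Big(\frac{dS}{ds}\Big)^2 ,
\]
which is the equation of Tracy and Widom~\cite{TW94} for the hard edge, here on the negative axis.

\subsection{The longest loop}

We now take $z=1$, so that $\Omega=\R$ and $F(\ell,\mu)=\E_\ell[e^{-\mu A};L\le1]$ with $L=\sup_u\ell_u$. Formula~\eqref{eq:Mexplicit} extends $\cM$ to $\R$. Let $\rho_0$ be the positive zero of $\cM$.

\begin{theorem}\label{thm:disk}
For $x>0$,
\[
\P_1(L\le x)=c\,x^{-\beta}\int_{\rho_0}^\infty w(s)\,\chi(1/x,s)\,ds .
\]
With all functions evaluated at $\rho_0$,
\[
\P_1(L\le x)\sim c\,w\,x^{1/2-\nu}e^{-\rho_0/x}\quad(x\downarrow0),\qquad
\P_1(L>x)\sim\frac{\lambda\,c\,I_w\,p}{\theta'c_{1-\alpha}\,r}\,x^{-\theta'}\quad(x\to\infty).
\]
\end{theorem}

\begin{corollary}\label{cor:maps}
Consider the rigid $O(n)$ model on quadrangulations with perimeter $2k$, at a non-generic critical point in the sense of~\cite{CCM}. Here $n\in(0,2)$ and $\nu=1\pm\frac1\pi\arccos(n/2)$, with the plus sign in the dilute phase. As $k\to\infty$, the length of the longest loop divided by $2k$ converges in distribution to the law in Theorem~\ref{thm:disk}.
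\end{corollary}

For $\kappa\ne4$, let $\P^\sph$ be the law of the $\CLE_\kappa$-decorated quantum sphere with $A=1$. Put $q=(2+2\nu)/\theta\in(2,3)$.

\begin{theorem}\label{thm:sphere}
Let $\kappa\neq4$ and $\mu\ge0$, and let $\rho>0$ solve $\cM(\rho)=\mu$. Then
\begin{equation}\label{eq:sphere}
\int_0^\infty t^{1-q}\Big(1-e^{-\mu t}\,\P^\sph\big(L\le t^{-1/\theta}\big)\Big)dt=-\Gamma(2-q)\,\frac{v(\rho)}{r(\rho)} .
\end{equation}
\end{theorem}

For example, percolation on the Brownian sphere corresponds to $\kappa=6$. In that case $a=-\frac13$, $\lambda=\frac1{2\pi}$, and
\[
\int_0^\infty t^{-3/2}\Big(1-e^{-\mu t}\,\P^\sph\big(L\le t^{-3/4}\big)\Big)dt=2\sqrt\pi\,\frac{w_-(\rho)}{w_+(\rho)},
\qquad \mu=\rho\,w_+^2-\frac{I_{w_+}^2}{2\pi}.
\]

Our last theorem concerns large surfaces with no long loop.

\begin{theorem}\label{thm:critical}
The function $w$ has a largest real zero $\rho_*$, and $\mu_*:=-\cM(\rho_*)$ is positive. For each $\ell>0$ there is $C(\ell)\in(0,\infty)$ such that, as $t\to\infty$,
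\[
\E_\ell\big[e^{\mu_*A};\,L\le1,\ A>t\big]\sim
\begin{cases}C(\ell)\,t^{-3/2},&\kappa<4,\\ C(\ell)\,t^{-2/3},&\kappa\ge4.\end{cases}
\]
If $\kappa\ne4$, then $\lim_{x\downarrow0}x^\theta\log\P^\sph(L\le x)=-\mu_*$.
\end{theorem}

Several ingredients of the proofs have earlier sources. The loop equation of the $O(n)$ model is known to be linear once the endpoint of the cut is fixed~\cite{Kos89,KS,BBG}, and Kostov~\cite{Kos96} related the matrix model to KdV solitons. The implicit equation for a multiplicative functional of L\'evy jumps appears in~\cite{CCM,HL}. In~\cite{SWX} it is evaluated for the Bessel function $g$ and identified as a string equation. Here the functional is itself the unknown. Equation~\eqref{eq:marchenko} is of Marchenko type~\cite{Mar}, and our commutator and scaling arguments follow the methods of Dyson~\cite{Dys} and Tracy and Widom~\cite{TW94,TW96}. Painlev\'e III was also predicted by Zamolodchikov~\cite{Zam} for a different loop observable, on a flat cylinder.

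\subsection{Outlook and perspectives}

\paragraph{1. Surfaces conditioned to have short loops.}
The exponent $3/2$ in Theorem~\ref{thm:critical} is that of pure gravity. The exponent $2/3$ corresponds to string susceptibility $1/3$. This suggests that the conditioned surface is Brownian at large scales in the dilute phase, and is a $3/2$-stable tree of small surfaces in the dense phase. We prove only the area asymptotics.

\paragraph{2. Other topologies.}
Theorem~\ref{thm:sphere} does not cover the critical sphere $\kappa=4$, where~\eqref{eq:sphere} degenerates. It would also be interesting to know whether the potential $V$ determines the law of the longest loop in positive genus.

\paragraph{Organization of the paper.}
Section~\ref{sec:prelim} recalls the cascade, its relation to LQG, and the first-passage formula. Section~\ref{sec:schr} studies the Schr\"odinger operator attached to a weight. Section~\ref{sec:main} proves Theorem~\ref{thm:main}, and Section~\ref{sec:piii} proves Theorem~\ref{thm:piii}. Section~\ref{sec:longest} treats the longest loop. Appendix~\ref{app} verifies the Bessel identities.

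\section{Preliminaries}\label{sec:prelim}

\subsection{The cascade and its area}\label{sec:cascade}

Let $\zeta$ be a centered L\'evy process with no Gaussian part and L\'evy measure $\mathbf 1_{h>0}h^{-1-\beta}dh$. Thus $\E[e^{-s\zeta_t}]=\exp(t\,\Gamma(-\beta)s^\beta)$. Let $\tau_\ell$ be its hitting time of $-\ell$. The laws $\P_\ell$ have the following properties.
\begin{enumerate}
\item[(P1)] The lengths $(\ell_i)$ of the first generation are distributed as the jumps of $\zeta$ before $\tau_\ell$, under the law of $\zeta$ weighted by $\tau_\ell^{-1}/\E[\tau_\ell^{-1}]$.
\item[(P2)] Given $(\ell_i)$, the subcascades and their areas $A_i$ are independent with laws $\P_{\ell_i}$, and $A=\sum_iA_i$.
\item[(P3)] Formula~\eqref{eq:area} holds, and $((\ell_u/\ell),A/\ell^\theta)$ has law $\P_1$ under $\P_\ell$.
\end{enumerate}
For $\nu\ne1$, the area is a constant multiple of the limit of the Malthusian martingale~\cite[Theorem 9]{CCM}. For $\nu=1$, it is a multiple of the limit of the derivative martingale~\cite{ADH}. We also use the Biggins transform~\cite[Theorem 1]{CCM}, which remains valid for $\nu=1$~\cite{ADH}:
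\begin{equation}\label{eq:biggins}
\E_\ell\Big[\sum_i\ell_i^{\,b}\Big]=\ell^{\,b}\,\frac{\sin\pi(2-\beta)}{\sin\pi(b-\beta)},\qquad b\in(\beta,\beta+1).
\end{equation}

\begin{lemma}\label{lem:max}
For $\ell,x>0$ we have $\P_\ell(L>x)\le(\ell/x)^{\theta'}$.
\end{lemma}
\begin{proof}
The ratio of sines in~\eqref{eq:biggins} equals $1$ at $b=\theta'$. Let $P_k(\ell)$ be the probability that some length in the first $k$ generations exceeds $x$, so $P_0=0$. If $P_{k-1}(h)\le(h/x)^{\theta'}$ for all $h$, then
\[
P_k(\ell)\le\E_\ell\sum_i\big(\mathbf 1_{\ell_i>x}+\mathbf 1_{\ell_i\le x}P_{k-1}(\ell_i)\big)\le\E_\ell\sum_i(\ell_i/x)^{\theta'}=(\ell/x)^{\theta'}.
\]
Let $k\to\infty$.
\end{proof}

\subsection{CLE on the quantum disk and sphere}

Set $\gamma=\min(\sqrt\kappa,4/\sqrt\kappa)$ and suppose $\kappa\ne4$. Draw an independent nested $\CLE_\kappa$ on a $\gamma$-quantum disk of boundary length $\ell$. For $\kappa>4$, use the generalized quantum disk and generalized quantum lengths. Then the loop lengths and a constant multiple of the quantum area satisfy (P1)--(P3); see~\cite{MSW1,MSW2,ACSW} for the lengths and~\cite{ARS,HL} for the area. For $\kappa=4$, the lengths are identified in~\cite{AG}.

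Let $\mathbb S$ be the infinite measure on $\gamma$-quantum spheres decorated by an independent full-plane $\CLE_\kappa$, with the area normalized in the same way. We use the following welding result of Ang, Cai, Sun and Wu~\cite{ACSW}. Choose a loop by counting measure, and order its two sides. Then the length $\ell$ of this loop and the cascades on its two sides have joint law
\begin{equation}\label{eq:weld}
C\,\ell^{-3-2\nu}\,d\ell\ \P_\ell\otimes\P_\ell
\end{equation}
for a constant $C\in(0,\infty)$, and the areas of the two sides add. The exponent comes from the welding factor $\ell$ and the mass $\ell^{-2-\nu}$ of each disk. The version with a marked point on each side gives~\eqref{eq:weld} after division by the two areas. The law $\P^\sph$ is $\mathbb S$ conditioned on $A=1$.

\subsection{Bessel functions}

Put
\[
\chi_0(x)=\sqrt{2x/\pi}\,K_a(x),\qquad \Delta(\ell)=\ell^\beta\chi_0(\ell).
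\]
Bessel's equation says that $\rho\mapsto\chi_0(\rho\ell)$ solves $f''=(\ell^2+V_0)f$, where $V_0=(a^2-\frac14)\rho^{-2}$. The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:bessel}
\begin{enumerate}
\item[(i)] The function $\chi_0(\rho\ell)$ solves~\eqref{eq:marchenko} with $\omega\equiv1$. Also, $0<\chi_0(x)\le e^{-x}$.
\item[(ii)] For $b\in\{1+a,1-a\}$ and $\rho\ge0$,
\[
c_b\,\ell^{b+1/2}\int_\rho^\infty s^{b-1/2}\chi_0(\ell s)\,ds=g_b(\rho\ell),\qquad g_b(0)=1 .
\]
\item[(iii)] As $\ell\downarrow0$, the ratio $\chi_0(\ell s)/\chi_0(\ell)$ tends to $s^{1/2-\alpha}$. It is at most $\max(e,\sqrt s)$ for $\ell\le1$.
\item[(iv)] As $\ell\downarrow0$, $\Delta(\ell)$ is of order $\ell^\theta$ if $\nu\ne1$, and of order $\ell^2\log(1/\ell)$ if $\nu=1$.
\end{enumerate}
\end{lemma}

Note that $\theta=2+a-\alpha$ and $\theta>\beta>1$. By (iv), $\Delta(\ell)=O(\ell)$ and $\ell^{\theta'}=o(\Delta(\ell))$. By (ii) and (iii), for fixed $M_1,M_2\ge0$,
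\begin{equation}\label{eq:gdiff}
g(M_1\ell)-g(M_2\ell)=c\,\Delta(\ell)\Big(\frac{M_2^\theta-M_1^\theta}\theta+o(1)\Big),\qquad\ell\downarrow0 .
\end{equation}

\subsection{The first-passage formula}

\begin{lemma}\label{lem:levy}
Let $G:(0,\infty)\to[0,1]$ be measurable and not almost everywhere equal to $1$. Suppose $1-G(h)=O(h^b)$ at $0$ for some $b>\beta$. Define
\[
\Psi(s)=\int_0^\infty\big(G(h)e^{-sh}-1+sh\big)h^{-1-\beta}\,dh,\qquad s\ge0 .
\]
Then $\Psi$ has a unique positive zero $\rho$, and
\begin{equation}\label{eq:levy}
\E_\ell\Big[\prod_iG(\ell_i)\Big]=\lambda\,\ell^\beta\int_\rho^\infty e^{-\ell s}\,\Psi'(s)\,ds .
\end{equation}
\end{lemma}
\begin{proof}
The function $\Psi$ is strictly convex, $\Psi(0)<0$, and $\Psi(s)-\Gamma(-\beta)s^\beta$ is bounded. Hence it has a unique positive zero $\rho$ and maps $(\rho,\infty)$ increasingly onto $(0,\infty)$.

By the exponential formula for Poisson point processes,
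\[
e^{-s\zeta_t-t\Psi(s)}\prod_{t'\le t}G(\zeta_{t'}-\zeta_{t'-})
\]
is a martingale, where the product runs over jump times. For $s>\rho$ it is bounded by $e^{s\ell}$ up to time $\tau_\ell$. Optional stopping gives $\E[e^{-\Psi(s)\tau_\ell}\prod G]=e^{-s\ell}$, with the product over the jumps before $\tau_\ell$. Multiply by $\Psi'(s)$ and integrate over $s>\rho$. This yields
\[
\E\Big[\tau_\ell^{-1}\prod G\Big]=\int_\rho^\infty e^{-\ell s}\Psi'(s)\,ds .
\]
The same computation with $G\equiv1$ and $\rho=0$ gives $\E[\tau_\ell^{-1}]=\Gamma(-\beta)\Gamma(1+\beta)\ell^{-\beta}=\ell^{-\beta}/\lambda$. Now use (P1).
\end{proof}

\section{The Schr\"odinger operator attached to a weight}\label{sec:schr}

\subsection{The integral equation}

Fix a weight $\omega$. Write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of $L^2(\omega(h)dh)$. Let $\cL$ be the space of measurable functions, defined everywhere on $(0,\infty)$, with finite norm. For $\rho\in\Omega$ put
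\[
\e(\ell)=e^{-\rho\ell},\qquad k(\ell,h)=\frac{e^{-\rho(\ell+h)}}{\ell+h},\qquad
\cT f(\ell)=f(\ell)+\lambda\langle k(\ell,\cdot),f\rangle .
\]
The operator with kernel $k$ is bounded by Hilbert's inequality, and it depends analytically on $\rho\in\Omega$. It is symmetric and nonnegative, because $k(\ell,h)=\int_\rho^\infty e^{-s\ell}e^{-sh}ds$. Therefore $\cT$ is a bijection of $\cL$, and $\|f\|\le\|\cT f\|$. Equation~\eqref{eq:marchenko} reads $\cT\chi=\e$.

It follows that $\chi(\ell,\rho)$ and $m=\lambda\langle\e,\chi\rangle$ are real-analytic in $\rho$, and that $m>0$. We will repeatedly use
\begin{equation}\label{eq:basic}
\cT'f=-\lambda\langle\e,f\rangle\e,\qquad
|f(\ell)-\cT f(\ell)|\le\lambda\,\ell^{-1}e^{-\rho\ell}\,\|\e\|\,\|f\| .
\end{equation}

\begin{lemma}\label{lem:schr}
We have
\begin{equation}\label{eq:schr}
\cT\chi'=(m-\ell)\e,\qquad \chi''=(\ell^2+V)\chi,\qquad V=2m^2-4\lambda\langle\ell\e,\chi\rangle .
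\end{equation}
For each $\rho_1\in\Omega$ there is $C<\infty$ such that
\begin{equation}\label{eq:jost}
|e^{\rho\ell}\chi-1|+|e^{\rho\ell}\chi'+\ell-m|\le C/\ell,\qquad \rho\ge\rho_1,\ \ell>0 .
\end{equation}
\end{lemma}
\begin{proof}
Differentiating $\cT\chi=\e$ gives the first identity. Together with~\eqref{eq:basic}, it gives~\eqref{eq:jost}. In particular $\ell^2\chi\in\cL$. A second differentiation gives
\[
\cT\chi''=\big(m'+\lambda\langle\e,\chi'\rangle\big)\e-m\ell\e+\ell^2\e .
\]
Since $(h^2-\ell^2)k(\ell,h)=(h-\ell)\e(\ell)\e(h)$, we also have
\[
\cT(\ell^2\chi)=\lambda\langle\ell\e,\chi\rangle\e-m\ell\e+\ell^2\e .
\]
Subtract, and use $m'=\lambda\langle\e,\chi'\rangle-\lambda\langle\ell\e,\chi\rangle$. We get $\cT(\chi''-\ell^2\chi)=2m'\e$, which is the second identity. Finally,
\[
\lambda\langle\e,\chi'\rangle=\lambda\langle\chi,\cT\chi'\rangle=m^2-\lambda\langle\ell\e,\chi\rangle,
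\]
which gives the third.
\end{proof}

\begin{lemma}\label{lem:large}
As $\rho\to\infty$,
\[
m=\frac{1-4a^2}{8\rho}+O(e^{-2\varepsilon\rho}),\qquad V=V_0+O(e^{-2\varepsilon\rho}).
\]
For each fixed $\ell$, we have $\chi(\ell,\rho)\sim\chi_0(\rho\ell)\sim e^{-\rho\ell}$.
\end{lemma}
\begin{proof}
Lemma~\ref{lem:schr} also holds for $\omega\equiv1$. In that case the solution is $\chi_0(\rho\ell)$, so the potential is $V_0$. By scaling, the corresponding function $m_0$ is a multiple of $1/\rho$. The relation $2m_0'=V_0$ then gives $m_0=(1-4a^2)/(8\rho)$.

For the given weight, let $\delta(\ell)=\chi(\ell,\rho)-\chi_0(\rho\ell)$. By Lemma~\ref{lem:bessel}(i), for $\rho\ge1$,
\[
0\le\cT\delta(\ell)=\lambda\int_\varepsilon^\infty k(\ell,h)\chi_0(\rho h)(1-\omega(h))\,dh\le Ce^{-\rho\ell-2\varepsilon\rho}.
\]
Thus $\|\delta\|=O(e^{-2\varepsilon\rho})$. By~\eqref{eq:basic}, $\delta(\ell)=O(e^{-\rho\ell-2\varepsilon\rho})$ for fixed $\ell$. Consequently $\langle\e,\chi\rangle$ and $\langle\ell\e,\chi\rangle$ differ from their values for $\omega\equiv1$ by $O(e^{-2\varepsilon\rho})$. The last identity in~\eqref{eq:schr} completes the proof.
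\end{proof}

\subsection{Solutions at zero energy}

Let $\cZ$ and $\cZ_0$ be the solution spaces of $f''=Vf$ and $f''=V_0f$. The space $\cZ_0$ is spanned by $\rho^{1/2\pm a}$ if $a\ne0$, and by $\sqrt\rho$ and $\sqrt\rho\log\rho$ if $a=0$. Its Green function grows polynomially, while $V-V_0$ decays exponentially. Variation of constants therefore gives a linear bijection $f\mapsto f_0$ from $\cZ$ to $\cZ_0$ such that
\[
|f-f_0|+|f'-f_0'|=O(e^{-\varepsilon\rho}),\qquad\rho\to\infty .
\]
This defines $w_\pm$. Their Wronskian is $w_+'w_--w_+w_-'=2a$.

For $f\in\cZ$, Lemma~\ref{lem:schr} gives $(f'\chi-f\chi')'=-\ell^2f\chi$. Hence
\begin{equation}\label{eq:J}
J_f(\ell,\rho):=\int_\rho^\infty f(s)\chi(\ell,s)\,ds=\ell^{-2}(f'\chi-f\chi') .
\end{equation}

\begin{lemma}\label{lem:low}
Fix $\rho>0$. Then $|\chi(\ell,s)|\le C\chi_0(\ell s)$ for $s\ge\rho$ and $\ell\le1$. For $f\in\cZ$, as $\ell\downarrow0$,
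\[
J_f(\ell,\rho)=\int_\rho^\infty f_0(s)\chi_0(\ell s)\,ds+\chi_0(\ell)\Big(\int_\rho^\infty\big(f(s)r(s)-f_0(s)s^{1/2-\alpha}\big)ds+o(1)\Big).
\]
\end{lemma}
\begin{proof}
Let $Y_\ell(s)=\chi(\ell,s)/\chi_0(\ell s)$. It tends to $1$ as $s\to\infty$, and
\[
\big(\chi_0(\ell s)^2Y_\ell'\big)'=\chi_0(\ell s)^2(V-V_0)Y_\ell .
\]
By~\eqref{eq:jost}, $\chi_0(\ell s)^2Y_\ell'$ tends to $0$. Integrating twice, we obtain
\[
Y_\ell(t)=1+\int_t^\infty B_\ell(t,s)\,(V-V_0)(s)\,Y_\ell(s)\,ds,\qquad
B_\ell(t,s)=\int_t^s\frac{\chi_0(\ell s)^2}{\chi_0(\ell x)^2}\,dx .
\]
Since $K_a$ is decreasing, the last integrand is at most $s/x$. Thus $0\le B_\ell(t,s)\le s^2/\rho$ for $s\ge t\ge\rho$. Gronwall's inequality and Lemma~\ref{lem:large} give $|Y_\ell(t)-1|\le Ce^{-\varepsilon t}$ for $t\ge\rho$, uniformly in $\ell$. This proves the first assertion.

By Lemma~\ref{lem:bessel}(iii), $B_\ell(t,s)\to\int_t^s(s/x)^{1-2\alpha}dx$. Dominated convergence in the Neumann series shows that $Y_\ell$ converges pointwise to the bounded solution $Y_0$ of the limiting Volterra equation. The function $t^{1/2-\alpha}Y_0(t)$ solves $f''=Vf$ and is exponentially close to $t^{1/2-\alpha}$. It therefore equals $r$. Finally,
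\[
J_f(\ell,\rho)-\int_\rho^\infty f_0(s)\chi_0(\ell s)\,ds=\chi_0(\ell)\int_\rho^\infty\big(fY_\ell-f_0\big)(s)\,\frac{\chi_0(\ell s)}{\chi_0(\ell)}\,ds .
\]
The factor $fY_\ell-f_0$ decays exponentially, uniformly in $\ell$. We conclude by Lemma~\ref{lem:bessel}(iii) and dominated convergence.
\end{proof}

\section{The Laplace functional and the string equation}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The last assertion follows from Lemmas~\ref{lem:schr} and~\ref{lem:large}. The two expressions in~\eqref{eq:main} agree by~\eqref{eq:J}. Fix $\mu\ge0$, and write $M=\mu^{1/\theta}$ and $F(\ell)=F(\ell,\mu)$.

\medskip\noindent\emph{Step 1: the fixed-point equation.}
The product of weights equals $1$ on $\{L\le\varepsilon\}$. By~\eqref{eq:area} and Lemma~\ref{lem:max}, we have $0\le g(M\ell)-F(\ell)\le(\ell/\varepsilon)^{\theta'}$. With~\eqref{eq:gdiff}, this gives
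\begin{equation}\label{eq:small}
F(\ell)=g(M\ell)+o(\Delta(\ell))=1+O(\Delta(\ell)),\qquad\ell\downarrow0 .
\end{equation}
By (P2), $F(\ell)=\E_\ell[\prod_iG(\ell_i)]$ with $G=\omega F$. This function satisfies the hypotheses of Lemma~\ref{lem:levy}. Let $\Psi$ and $\rho=\rho(\mu)>0$ be as in that lemma. Then
\begin{equation}\label{eq:fixed}
\ell^{-\beta}F(\ell)=\lambda\int_\rho^\infty e^{-\ell s}\Psi'(s)\,ds .
\end{equation}

\medskip\noindent\emph{Step 2: linearization.}
Let $\psi(\ell)=\ell^{2-\beta}F(\ell)$. It is bounded near $0$, and by~\eqref{eq:fixed} it decays exponentially at infinity. Hence $\psi\in\cL$. Integrating~\eqref{eq:fixed} by parts twice gives
\[
\psi(\ell)=\lambda e^{-\rho\ell}\big(\ell\Psi'(\rho)+\Psi''(\rho)\big)+\lambda\int_\rho^\infty e^{-\ell s}\Psi'''(s)\,ds .
\]
The definition of $\Psi$ gives $\Psi'''(s)=-\int_0^\infty e^{-sh}\psi(h)\omega(h)\,dh$. Therefore
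\[
\cT\psi=\lambda\Psi''(\rho)\,\e+\lambda\Psi'(\rho)\,\ell\e .
\]
We know that $\cT\chi=\e$ and $\cT(m\chi-\chi')=\ell\e$. Since $\cT$ is injective, $\psi=B_1\chi-B_2\chi'$ for two constants $B_1,B_2$. Let $f\in\cZ$ have $f'(\rho)=B_1$ and $f(\rho)=B_2$. By~\eqref{eq:J},
\begin{equation}\label{eq:FJ}
F(\ell)=\ell^\beta J_f(\ell,\rho)\qquad\text{for all }\ell>0 .
\end{equation}

\medskip\noindent\emph{Step 3: identification of $f$.}
Let $\widetilde w=w_-$ if $a\ne0$. If $a=0$, let $\widetilde w\in\cZ$ correspond to $\sqrt\rho\log\rho$. Write $f=b_1w+b_2\widetilde w$. Lemmas~\ref{lem:bessel}(ii) and~\ref{lem:low} give, as $\ell\downarrow0$,
\[
\ell^\beta J_w=c^{-1}+O(\ell),\qquad
\ell^\beta J_{\widetilde w}\sim\begin{cases}\ell^{2a}/c_{1-a},&a\ne0,\\ \log(1/\ell)/c_1,&a=0.\end{cases}
\]
For $a\ne0$ we used $2a<1$ to absorb the error $O(\Delta(\ell))$. For $a=0$ we substituted $x=\ell s$ in the main term.

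By~\eqref{eq:small}, $F=1+O(\ell)$. If $a\le0$, boundedness of $F$ forces $b_2=0$, and then $b_1=c$. If $a>0$, letting $\ell\downarrow0$ gives $b_1=c$. We then have $b_2\ell^{2a}=O(\ell)$, so $b_2=0$. In every case $f=cw$, and~\eqref{eq:FJ} becomes~\eqref{eq:main} with $\rho=\rho(\mu)$.

\medskip\noindent\emph{Step 4: the string equation.}
Apply Lemmas~\ref{lem:bessel}(ii) and~\ref{lem:low} to $F=c\,\ell^\beta J_w$. This gives
\[
F(\ell)=g(\rho\ell)+c\,\Delta(\ell)\Big(\int_\rho^\infty(wr-s^{\theta-1})\,ds+o(1)\Big).
\]
On the other hand,~\eqref{eq:small} and~\eqref{eq:gdiff} give
\[
F(\ell)=g(\rho\ell)+c\,\Delta(\ell)\Big(\frac{\rho^\theta-\mu}\theta+o(1)\Big).
\]
Comparing the two expansions yields $\cM(\rho(\mu))=\mu$.

It remains to show that $\rho(\mu)$ is the largest root. The value $\Psi(s)$ is nonincreasing in $\mu$, and it is continuous in $\mu$ by dominated convergence. As a function of $s$, it changes sign exactly at $\rho(\mu)$. Hence $\rho(\mu)$ is continuous and nondecreasing. It is unbounded, because $\cM$ is continuous and $\cM(\rho(\mu))=\mu$. Any $\widetilde\rho>\rho(\mu)$ thus equals $\rho(\widetilde\mu)$ for some $\widetilde\mu>\mu$, and $\cM(\widetilde\rho)=\widetilde\mu>\mu$.
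\end{proof}

\section{Scaling and the Painlev\'e equation}\label{sec:piii}

In this section $\omega=\omega_z$ and $\Lambda=z\lambda$. Define
\[
R(\ell,\rho)=\int_\rho^\infty\chi(\ell,s)\,p(s)\,ds,\qquad D=\rho\,\partial_\rho-\ell\,\partial_\ell .
\]
Equation~\eqref{eq:marchenko} would be scale invariant if the weight had no jump at $1$. The next lemma computes the contribution of that jump.

\begin{lemma}\label{lem:scaling}
We have $D\chi=-\Lambda pR$ and $(\rho m)'=\Lambda p^2$.
\end{lemma}
\begin{proof}
Let $\widetilde R=\cT^{-1}k(\cdot,1)$. By symmetry of $\cT$ and~\eqref{eq:marchenko} at $\ell=1$,
\begin{equation}\label{eq:eR}
\lambda\langle\e,\widetilde R\rangle=\lambda\langle\chi,k(\cdot,1)\rangle=e^{-\rho}-p .
\end{equation}
Differentiating in $\rho$ gives $\cT\widetilde R'=\lambda\langle\e,\widetilde R\rangle\e-e^{-\rho}\e=-p\,\e$. Thus $\widetilde R'=-p\chi$. By~\eqref{eq:basic}, $\widetilde R(\ell,\rho)\to0$ as $\rho\to\infty$. Hence $\widetilde R=R$.

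Equation~\eqref{eq:marchenko} shows that $\chi$ is smooth in $\ell$, and that
\[
|\ell\,\partial_\ell\chi|\le|\rho|\,\ell\,|\chi|+\lambda\langle k(\ell,\cdot),|\chi|\rangle .
\]
So $\ell\,\partial_\ell\chi\in\cL$. By Cauchy--Schwarz, it also shows that $\chi=O(\ell^{-1/2})$ at $0$. Therefore, for $u=k(\ell,\cdot)$ or $u=\e$,
\begin{equation}\label{eq:ibp}
\int_0^\infty\partial_h\big(h\,u(h)\chi(h)\big)\,\omega_z(h)\,dh=z\,u(1)\,p .
\end{equation}
Now apply $D$ to~\eqref{eq:marchenko}. We have $D\e=0$ and $Dk(\ell,h)=\partial_h(hk(\ell,h))$. By~\eqref{eq:ibp}, the result is $\cT(D\chi)=-\Lambda p\,k(\cdot,1)$. This proves the first identity. For the second,~\eqref{eq:ibp} and~\eqref{eq:eR} give
\[
(\rho m)'=\lambda\int_0^\infty\partial_h(h\,\e\chi)\,\omega_z\,dh+\lambda\langle\e,D\chi\rangle
=\Lambda e^{-\rho}p-\Lambda p(e^{-\rho}-p)=\Lambda p^2 .\qedhere
\]
\end{proof}

We also need a form of Sturm comparison.

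\begin{lemma}\label{lem:sturm}
If $\rho_1\in\Omega$ and some $f\in\cZ$ is positive on $(\rho_1,\infty)$, then $\chi(\ell,\cdot)>0$ on $[\rho_1,\infty)$ for every $\ell>0$.
\end{lemma}
\begin{proof}
Otherwise $\chi(\ell,\cdot)$ has a largest zero $\rho_2\ge\rho_1$, at which $\chi'>0$. Then~\eqref{eq:J} gives $0<\ell^2J_f(\ell,\rho_2)=-f(\rho_2)\chi'(\ell,\rho_2)\le0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:piii}]
Set $H=\Lambda p^2$ and $y=\rho+H$. By Lemmas~\ref{lem:large} and~\ref{lem:scaling}, we have $\sigma'=-H$, $\sigma\to0$ and $p\sim e^{-\rho}$. This gives the asymptotics in~\eqref{eq:piii}. The formula for $V$ is a restatement of $V=2m'$. Moreover,
\begin{equation}\label{eq:VH}
\rho^2V=2\rho H+2\sigma-\frac{1-4a^2}4,\qquad\text{and hence}\qquad 2V+\rho V'=2H' .
\end{equation}

We first show that
\begin{equation}\label{eq:y}
y=w_+w_- .
\end{equation}
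Products of solutions of $f''=Wf$ span the solution space of $X'''=4WX'+2W'X$. Since $p''=(1+V)p$, we have $H'''=4(1+V)H'+2V'H$. By~\eqref{eq:VH},
\[
y'''-4Vy'-2V'y=4H'-4V-2\rho V'=0 .
\]
So $y$ is a linear combination of products of elements of $\cZ$. It is exponentially close to the same combination of products of elements of $\cZ_0$. These products are spanned by $\rho,\rho^{1\pm2a}$ if $a\ne0$, and by $\rho,\rho\log\rho,\rho\log^2\rho$ if $a=0$. No nontrivial combination of them is exponentially small. Since $y-\rho$ is exponentially small,~\eqref{eq:y} follows.

From~\eqref{eq:y}, the Wronskian of $w_\pm$, and $H=\Lambda p^2$, we get
\[
2yy''-y'^2-4Vy^2=-4a^2,\qquad 2HH''-H'^2-4(1+V)H^2=0 .
\]
Multiply the first equation by $H$ and the second by $y$, and subtract. Since $y''=H''$ and $y'=1+H'$, this gives
\[
\rho H'^2-2HH'=(1-4a^2)H+4Hy(\rho V-H).
\]
Multiply by $\rho$, add $H^2$, and use~\eqref{eq:VH}. We obtain
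\[
(\rho H'-H)^2=4a^2H^2+4Hy(\rho H+2\sigma),
\]
which is~\eqref{eq:piii}.

For $\rho>0$ we have $y>0$, so $w_\pm>0$. Hence $\cM'=\theta wr>0$ there, and $p>0$ by Lemma~\ref{lem:sturm}. The Wronskian and~\eqref{eq:y} give
\begin{equation}\label{eq:wlog}
y\,w_\pm'=(y'/2\pm a)\,w_\pm .
\end{equation}
Integrating this equation proves~\eqref{eq:wexplicit}.

For $f=w_\pm$, put $b_f=\frac12\pm a$. Substituting $y=\rho+\Lambda p^2$ in~\eqref{eq:wlog}, and using $I_f=J_f(1,\cdot)$, we get
\begin{equation}\label{eq:If}
\rho f'=b_ff-\Lambda pI_f,\qquad I_f'=-fp .
\end{equation}
It follows that
\[
(\rho\,wr-\Lambda I_wI_r)'=(1+b_w+b_r)\,wr=\theta\,wr .
\]
Both sides of~\eqref{eq:Mexplicit} therefore have the same derivative, and both are $\rho^\theta+o(1)$ at infinity. This proves~\eqref{eq:Mexplicit}. If $\kappa\le4$, then $\theta=2$ and $wr=y=\rho-\sigma'$, so~\eqref{eq:M} gives $\cM=\rho^2-2\sigma$.
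\end{proof}

\section{The longest loop}\label{sec:longest}

From now on $z=1$. The functions $\chi(\ell,\cdot)$, $w_\pm$ and $\cM$ are then real-analytic on $\R$, and $\cM'=\theta wr$ on $\R$.

\subsection{The disk}

\begin{proof}[Proof of Theorem~\ref{thm:disk}]
By scaling, $\P_1(L\le x)=F(1/x,0)$. The formula is then Theorem~\ref{thm:main}. By~\eqref{eq:main} and~\eqref{eq:jost},
\[
F(\ell,0)=c\,\ell^{\beta-1}e^{-\rho_0\ell}\big(w(\rho_0)+O(1/\ell)\big),\qquad\ell\to\infty,
\]
which gives the lower tail.

For the upper tail we compute $\partial_\ell F$. Lemma~\ref{lem:scaling} gives
\[
\ell\,\partial_\ell J_w=\int_\rho^\infty w\,(s\chi'+\lambda pR)\,ds .
\]
Integrate each term by parts, using~\eqref{eq:If}, $1+b_w=\beta$ and $R'=-p\chi$:
\[
\int_\rho^\infty s\,w\chi'\,ds=-\rho w\chi-\beta J_w+\lambda\int_\rho^\infty pI_w\chi\,ds,\qquad
\lambda\int_\rho^\infty wpR\,ds=\lambda I_wR-\lambda\int_\rho^\infty pI_w\chi\,ds .
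\]
Thus $\ell\,\partial_\ell F=c\,\ell^\beta(\lambda I_wR-\rho w\chi)$. At $\rho=\rho_0$, equation~\eqref{eq:Mexplicit} gives $\rho w=\lambda I_wI_r/r$.

The Schr\"odinger equations for $\chi$ and $p$ give $(1-\ell^2)R=\chi'p-\chi p'$. Together with~\eqref{eq:J}, this yields $I_r\chi/r-R=\ell^2(pJ_r/r-R)$. Therefore
\begin{equation}\label{eq:density}
-\partial_\ell F(\ell,0)=\lambda\,c\,I_w\,\ell^{\beta+1}\Big(\frac prJ_r(\ell,\rho_0)-R(\ell,\rho_0)\Big).
\end{equation}
By Lemmas~\ref{lem:bessel} and~\ref{lem:low}, $J_r\sim\ell^{\alpha-3/2}/c_{1-\alpha}$ and $R=O(\chi_0(\ell))=o(1)$ as $\ell\downarrow0$. Note that $\beta+\alpha-\frac12=\theta'-1$. Integrating~\eqref{eq:density} from $0$ to $1/x$ gives the upper tail. Its constant is positive by Lemma~\ref{lem:sturm}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:maps}]
By~\cite[Theorem 1]{CCM}, the half-lengths of the loops, indexed by the Ulam tree and divided by $k$, converge in distribution in $\ell^\infty$ to the cascade with law $\P_1$. The supremum over all vertices other than the root is a continuous function on $\ell^\infty$.
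\end{proof}

\subsection{Large disks with no long loop}

Let $\mathfrak m_\ell$ be the law of $A$ under $\P_\ell$ restricted to $\{L\le1\}$. Its Laplace transform is $F(\ell,\cdot)$.

\begin{proof}[Proof of Theorem~\ref{thm:critical}, except for the last assertion]
Suppose that $w>0$ on $\R$. Let $\xi=w'/w-2m$. Then $\xi'=-(w'/w)^2$, and $\xi\to0$ at $+\infty$. Since $w'>0$ for large $\rho$, we have $\xi>0$ everywhere. As $m>0$, it follows that $\xi'\le-\xi^2$, that is, $(1/\xi)'\ge1$. This is impossible for a positive function on all of $\R$. Hence $w$ has a largest zero $\rho_*$, and $w'(\rho_*)>0$.

If $\kappa\ge4$, then $r=w$. If $\kappa<4$, we claim that $r>0$ on $[\rho_*,\infty)$. Otherwise, let $\rho_1\ge\rho_*$ be the largest zero of $r$. The Wronskian is nonzero, so $w(\rho_1)>0$ and $w/r\to+\infty$ as $\rho\downarrow\rho_1$. This contradicts $(w/r)'=2a/r^2>0$.

In both cases $\cM'>0$ on $(\rho_*,\infty)$, and $\chi>0$ on $[\rho_*,\infty)$ by Lemma~\ref{lem:sturm}. By~\eqref{eq:Mexplicit}, $\mu_*=\lambda I_w(\rho_*)I_r(\rho_*)>0$.

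The function $\mu\mapsto c\,\ell^\beta J_w(\ell,\cM^{-1}(\mu))$ is thus a real-analytic continuation of $F(\ell,\cdot)$ to $(-\mu_*,\infty)$. The Laplace transform of a positive measure is singular at its abscissa of convergence~\cite[Chapter II, Theorem 5b]{Wid}. Hence the Laplace transform of $\mathfrak m_\ell$ converges for $\mu>-\mu_*$ and equals this continuation. Using $\cM'=\theta wr$ and $(\chi/r)'=-\ell^2J_r/r^2$, we find
\begin{equation}\label{eq:dmu}
\partial_\mu F=-\frac{c\,\ell^\beta\chi}{\theta r},\qquad
\partial_\mu^2F=\frac{c\,\ell^{\beta+2}J_r}{\theta^2\,w\,r^3} .
\end{equation}

Let $\mu\downarrow-\mu_*$, and let $C$ denote positive constants depending on $\ell$.
\begin{itemize}
\item If $\kappa<4$, then $\mu+\mu_*\sim C(\rho-\rho_*)^2$, so $\partial_\mu^2F\sim C(\mu+\mu_*)^{-1/2}$.
\item If $\kappa\ge4$, then $\mu+\mu_*\sim C(\rho-\rho_*)^3$, so $-\partial_\mu F\sim C(\mu+\mu_*)^{-1/3}$.
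\end{itemize}
Karamata's Tauberian theorem~\cite[Theorem 1.7.1]{BGT} now gives
\[
\int_0^ts^je^{\mu_*s}\,\mathfrak m_\ell(ds)\sim Ct^{b},
\]
with $(j,b)=(2,\frac12)$ in the first case and $(j,b)=(1,\frac13)$ in the second. Integration by parts yields $\int_t^\infty e^{\mu_*s}\mathfrak m_\ell(ds)\sim Ct^{b-j}$, as claimed.
\end{proof}

\subsection{The sphere}

Let $\kappa\ne4$. Write $\mathfrak m=\mathfrak m_1$ and $\Phi(\mu)=F(1,\mu)=c\,I_w(\rho)$.

\begin{lemma}\label{lem:T}
Under $\P^\sph$, the variable $T=L^{-\theta}$ has law $Z^{-1}t^q\,(\mathfrak m*\mathfrak m)(dt)$ for some $Z\in(0,\infty)$.
\end{lemma}
\begin{proof}
By~\eqref{eq:weld}, the number of loops longer than $x>0$ has finite $\mathbb S$-integral. So a longest loop exists $\mathbb S$-almost everywhere. It is unique, by~\eqref{eq:weld} and because $L$ has no atoms under $\P_\ell$. A loop of length $\ell$ is the longest one exactly when both of its sides have $L\le\ell$. By~\eqref{eq:weld} and scaling, the pair $(L,A/L^\theta)$ has law
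\[
C\,\ell^{-3-2\nu}d\ell\otimes(\mathfrak m*\mathfrak m)(dt).
\]
Change variables to $A=\ell^\theta t$. The pair $(A,A/L^\theta)$ then has law proportional to $A^{-1-q}dA\otimes t^q(\mathfrak m*\mathfrak m)(dt)$. The second factor is a finite measure, because $\mathfrak m$ has exponential moments.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sphere}]
Regard $U=v/r$ as a function of $\mu=\cM(\rho)$. It is analytic in a neighborhood of $[0,\infty)$. We have $q-2=2\alpha/\theta$, and $U\sim\mu^{q-2}$ as $\mu\to\infty$.

We show that $U$ and the left side of~\eqref{eq:sphere} satisfy proportional differential equations. From $(v/r)'=2\alpha/r^2$ and~\eqref{eq:dmu} at $\ell=1$,
\[
\partial_\mu U=\frac{2\alpha}{\theta\,wr^3},\qquad
\partial_\mu^2(\Phi^2)=\frac{2c^2\,(p^2wr+I_wI_r)}{\theta^2\,wr^3}.
\]
By~\eqref{eq:y} and~\eqref{eq:Mexplicit}, we have $vr=\rho+\lambda p^2$ and $\mu=\rho wr-\lambda I_wI_r$. Hence
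\begin{equation}\label{eq:Uode}
(q-2)U-\mu\,\partial_\mu U=\frac{2\alpha}{\theta\,wr^3}\,(vr\cdot wr-\mu)=\frac{\alpha\lambda\theta}{c^2}\,\partial_\mu^2(\Phi^2).
\end{equation}

Next let $\Theta(t)=\P^\sph(T<t)$, which is $O(t^q)$ at $0$ by Lemma~\ref{lem:T}. Define
\[
W(\mu)=\int_0^\infty t^{1-q}e^{-\mu t}\,\Theta(t)\,dt .
\]
For $\mu>0$, Lemma~\ref{lem:T} and integration by parts give
\begin{equation}\label{eq:Wode}
\partial_\mu^2(\Phi^2)=Z\int_0^\infty t^{2-q}e^{-\mu t}\,d\Theta(t)=Z\big((q-2)W-\mu\,\partial_\mu W\big).
\end{equation}
Set $C_0=\alpha\lambda\theta Z/c^2$. By~\eqref{eq:Uode} and~\eqref{eq:Wode}, $U-C_0W$ is a multiple of $\mu^{q-2}$. Since $W\to0$ as $\mu\to\infty$, the multiple is $1$.

Let $B(\mu)$ be the left side of~\eqref{eq:sphere}. Then $B=W-\Gamma(2-q)\mu^{q-2}$, so
\[
U=C_0B+\big(1+C_0\Gamma(2-q)\big)\mu^{q-2}.
\]
The derivative $\partial_\mu B=\int_0^\infty t^{2-q}e^{-\mu t}\,\P^\sph(T\ge t)\,dt$ stays bounded as $\mu\downarrow0$, because $q<3$ and $T$ has exponential moments. The derivative of $U$ also stays bounded, while that of $\mu^{q-2}$ does not. Therefore $C_0=-1/\Gamma(2-q)$, and $B=-\Gamma(2-q)U$. The identity extends to $\mu=0$ by continuity.
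\end{proof}

\begin{proof}[Proof of the last assertion of Theorem~\ref{thm:critical}]
By Lemma~\ref{lem:T}, $\E^\sph[e^{\mu T}]<\infty$ for every $\mu<\mu_*$. Hence $\limsup_{t\to\infty}t^{-1}\log\P^\sph(T\ge t)\le-\mu_*$. Conversely, for $\delta>0$,
\[
Z\,\P^\sph(T\ge t)\ge t^q\,\Phi(0)\,e^{-\mu_*(1+\delta)t}\int_{(t,(1+\delta)t]}e^{\mu_*s}\,\mathfrak m(ds).
\]
By the first part of the theorem, the last integral is asymptotic to a positive multiple of a power of $t$. Let $t\to\infty$ and then $\delta\downarrow0$, and put $t=x^{-\theta}$.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:bessel}}\label{app}

For $|a|<\frac12$ and $x>0$, we use the formula~\cite[6.627]{GR}
\[
\int_0^\infty\frac{y^{-1/2}e^{-y}K_a(y)}{x+y}\,dy=\frac{\pi\,e^xK_a(x)}{\sqrt x\,\cos\pi a}.
\]
Multiplying by $x$ and letting $x\to\infty$ gives $\int_0^\infty y^{-1/2}e^{-y}K_a(y)\,dy=\pi\sqrt{\pi/2}/\cos\pi a$. Since $y/(x+y)=1-x/(x+y)$, we deduce
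\[
\lambda\int_0^\infty\frac{e^{-y}\chi_0(y)}{x+y}\,dy=1-e^x\chi_0(x).
\]
This proves (i) after rescaling. It also shows that $e^x\chi_0(x)$ is increasing.

Part (ii) follows from $\frac d{dx}(x^bK_b(x))=-x^bK_{b-1}(x)$, the symmetry $K_{-a}=K_a$, and $g_b(0)=1$.

As $x\downarrow0$, $K_a(x)$ is asymptotic to a positive multiple of $x^{-\alpha}$ if $\alpha>0$, and to $\log(1/x)$ if $\alpha=0$. This gives (iv) and the limit in (iii). For $s\ge1$, the bound in (iii) holds because $K_a$ is decreasing. For $s\le1$, it holds because $e^x\chi_0(x)$ is increasing.\qed

\end{document}
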